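\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[equation]{Remark}
\newtheorem{Question}[equation]{Question}

\begin{document}

\title{Extremal problems for conjugate matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether the sharp $L^p$ inequalities for harmonic conjugates survive when analytic functions are replaced by triangular matrices. For every $1<p<\infty$ we prove the Gohberg--Krein conjecture on the best constant in Matsaev's theorem, and we show that the triangular projection has norm $1/\sin(\pi/p)$ on the Schatten class $S_p$. Applied to truncated Toeplitz operators, the method gives the $\ell^p$ norm of the Riesz--Titchmarsh transform and both best constants in the Plancherel--P\'olya inequality. The proofs combine Jensen's inequality for determinants with tracial joint spectral measures.
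\end{abstract}

\maketitle

\section{Introduction}

The dual extremal problem
\begin{equation}\label{eq:dual}
\dist_p(\psi,H^p):=\inf\{\|\psi-g\|_p: g\in H^p\}
\end{equation}
asks how well a function on the unit circle $\T$ can be approximated from the Hardy space. For $p=\infty$, Nehari's theorem identifies it with the norm of a Hankel operator. Chalendar, Garcia, Ross and Timotin \cite{CGRT} studied that case for $\psi=\bar z^n\chi_E$. Their lower bounds come from two sources: sharp estimates for harmonic conjugates, and the compression of a function to a truncated Toeplitz operator.

For $1<p<\infty$, the problem \eqref{eq:dual} is governed by conjugation itself. Put $p^*=\max\{p,p/(p-1)\}$. Pichorides \cite{Pi} and Cole (see \cite{Gam}) proved that conjugation has norm $\cot(\pi/2p^*)$ on $L^p$. Hollenbeck and Verbitsky \cite{HV} proved that the Riesz projection $P_+$ has norm $1/\sin(\pi/p)$. With $P_-=I-P_+$, the latter result says that
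\begin{equation}\label{eq:HV}
\sin(\pi/p)\,\|P_-\psi\|_p\le \dist_p(\psi,H^p)\le\|P_-\psi\|_p .
\end{equation}

In this paper we ask whether such sharp estimates survive compression. An analytic function compresses to a triangular matrix, and $P_+$ becomes the triangular projection $\mathcal T$. This leads to two old problems.

The first concerns Schatten norms. Matsaev \cite{Ma} proved that $\|\Im T\|_p\le C_p\|\Re T\|_p$ for Volterra operators $T$, and in particular for nilpotent matrices. Gohberg and Krein \cite[Ch.~III]{GK} showed that $C_p\ge\cot(\pi/2p^*)$, with equality when $p^*$ is a power of $2$, and conjectured that equality always holds. The norm of $\mathcal T$ was found for $p^*=4$ by Neuwirth and Ricard \cite{NR}.

The second concerns the operators
\begin{equation}\label{eq:RT}
(R_\beta a)_k=\frac{\sin\pi\beta}{\pi}\sum_{j\in\Z}\frac{a_j}{k-j+\beta},\qquad 0<\beta<1,
\end{equation}
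on $\ell^p(\Z)$. In 1926 Titchmarsh \cite{Ti} asserted that $R_{1/2}$ has the same norm as the Hilbert transform $\mathcal H$ on $L^p(\R)$, but he withdrew the proof. Laeng \cite{La} conjectured that $R_\beta$ has the same norm as $\cos(\pi\beta)I+\sin(\pi\beta)\mathcal H$. Ba\~nuelos and Kwa\'snicki settled the related question for the kernel $1/\pi k$ \cite{BK1}, and they proved Titchmarsh's assertion when $p^*$ is an even integer \cite{BK2}. We know of no earlier solution of these problems for general $p$.

We solve them for all $1<p<\infty$. In Section~\ref{se:real} we show that every homogeneous $L^p$ inequality among the functions $\Re(e^{-i\alpha}F)$, with $F$ analytic, also holds for matrices. In particular,
\[
\|\Im T\|_p\le\cot\Big(\frac{\pi}{2p^*}\Big)\|\Re T\|_p
\]
whenever $T$ has real spectrum. In Section~\ref{se:Toeplitz} we specialize to truncated Toeplitz operators. This proves Laeng's conjecture, and hence
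\[
\|R_{1/2}\|_{\ell^p\to\ell^p}=\cot\Big(\frac{\pi}{2p^*}\Big).
\]
It also gives the best constants in the Plancherel--P\'olya inequality, a problem studied by Lubinsky \cite{Lu}. The triangular projection does not follow from this transference principle. With two further determinant inequalities we prove in Section~\ref{se:proj} that
\[
\sup_n\|\mathcal T\|_{S_p^n\to S_p^n}=\frac1{\sin(\pi/p)}.
\]
Section~\ref{se:general} deduces that \eqref{eq:HV} holds for matrix symbols of any size, with the same constant.

Our main external tool is a theorem of Hein\"avaara \cite{He}, which attaches a positive measure on the plane to any pair of Hermitian matrices. The point of Section~\ref{se:real} is that this measure satisfies a Jensen inequality with respect to the eigenvalues of $T$. The use of subharmonic minorants is due to Pichorides and Cole, and the use of determinants in this problem goes back to Matsaev.

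\section{Preliminaries}

Norms on $\T$ refer to normalized Lebesgue measure. We write $M_n$ for the complex $n\times n$ matrices and $S_p^n$ for $M_n$ with the norm $\|T\|_p=(\tr|T|^p)^{1/p}$. The operator norm is $\|T\|$. Eigenvalues $\lambda_j(T)$ are counted with algebraic multiplicity, and scalars stand for multiples of the identity. If $T$ is a number, a function or a matrix, we put
\[
T_\alpha:=\Re(e^{-i\alpha}T)=\tfrac12(e^{-i\alpha}T+e^{i\alpha}T^*).
\]
Thus $T_0=\Re T$ and $T_{\pi/2}=\Im T$. The symbol $\E$ denotes the mean over $\alpha\in[0,2\pi]$. With $c_p:=\E|\cos\alpha|^p$, we have $\E|z_\alpha|^p=c_p|z|^p$ for $z\in\C$.

Applying Jensen's inequality to the polynomial $u\mapsto\det(S+uS^*)$ gives
\begin{equation}\label{eq:Jensen}
\E\log|\det 2S_\alpha|\ge\log|\det S|,\qquad S\in M_n,
\end{equation}
with equality when $n=1$.

\subsection{Inequalities for analytic functions}
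The first inequality below is from \cite{Pi}, the second from \cite{Es,Ve}, and the third from \cite{Ve}.

\begin{Lemma}\label{le:scalar}
Let $1<p<\infty$ and let $F$ be an analytic polynomial. If $F(0)$ is real, then
\[
\|\Im F\|_p\le\cot\Big(\frac\pi{2p^*}\Big)\|\Re F\|_p,\qquad
\|F\|_p\le\csc\Big(\frac\pi{2p^*}\Big)\|\Re F\|_p .
\]
If $F(0)=0$, then $\|\Re F\|_p\le\cos(\pi/2p^*)\|F\|_p$. All three constants are sharp among polynomials with $F(0)=0$.
\end{Lemma}

Let $\gamma_p(\alpha)$ be the least constant such that $\|F_\alpha\|_p\le\gamma_p(\alpha)\|F_0\|_p$ whenever $F(0)=0$. It equals the norm of $\cos(\alpha)I+\sin(\alpha)\mathcal H$ on $L^p(\R)$, which was computed by Hollenbeck, Kalton and Verbitsky \cite{HKV}. In particular, $\gamma_p(\pi/2)=\cot(\pi/2p^*)$.

We also need the following theorem of Poletsky \cite{Po} and Bu and Schachermayer \cite{BS}.

\begin{Lemma}\label{le:Poletsky}
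If $V:\C\to\R$ is continuous, then
\[
U(z):=\inf\Big\{\int_\T V\circ F: F\text{ an analytic polynomial},\ F(0)=z\Big\}
\]
is either subharmonic or identically $-\infty$.
\end{Lemma}

\subsection{Tracial joint spectral measures}
The next statement is the main theorem of \cite{He}, applied to the pair $(\Re T,\Im T)$.

\begin{Lemma}\label{le:He}
For each $T\in M_n$ there is a positive Borel measure $\mu_T$ on $\C\setminus\{0\}$ such that
\begin{equation}\label{eq:He}
\int g(z_\alpha)\,d\mu_T(z)=\int_0^1\tr g(tT_\alpha)\,\frac{1-t}{t}\,dt
\end{equation}
for every $\alpha$ and every Borel function $g:\R\to\R$ with $g(0)=0$ and $g(x)/x$ locally integrable.
\end{Lemma}

Taking characteristic functions for $g$ shows that $\mu_T$ has bounded support and gives no mass to lines that miss the origin. Taking $g(x)=|x|^p$ gives
\begin{equation}\label{eq:pmoment}
p(p+1)\int|z_\alpha|^p\,d\mu_T(z)=\|T_\alpha\|_p^p,\qquad p>0.
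\end{equation}
Hence $\int|z|^p\,d\mu_T<\infty$ for all $p>0$. Finally, take $g(x)=x^k$ and compare the coefficients of $e^{-ik\alpha}$ to get
\begin{equation}\label{eq:kmoment}
\int z^k\,d\mu_T(z)=\sum_{j}\int_0^1\big(t\lambda_j(T)\big)^k\,\frac{1-t}{t}\,dt,\qquad k\ge1.
\end{equation}

\subsection{Truncated Toeplitz operators}
For a function $\psi:\T\to M_d$ let
\[
A_{n,\psi}=\big(\widehat\psi(j-k)\big)_{0\le j,k<n},
\]
and let $\|\psi\|_p^p=\int_\T\tr|\psi|^p$. We need two elementary facts.

\begin{Lemma}\label{le:Szego}
If $\psi$ is an $M_d$-valued trigonometric polynomial and $1\le p<\infty$, then $n^{-1}\|A_{n,\psi}\|_p^p\to\|\psi\|_p^p$.
\end{Lemma}

\begin{proof}
The matrix $A_{n,\psi}$ differs from the corresponding block circulant by a matrix whose rank and norm are bounded in $n$. The circulant is unitarily equivalent to $\bigoplus_{k<n}\psi(e^{2\pi ik/n})$, so the claim reduces to the convergence of Riemann sums.
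\end{proof}

\begin{Lemma}\label{le:Clark}
Let $Q(z)=\sum_{j=1}^{n-1}b_jz^j$ with $b_{n-j}=\overline{b_j}$, and put $f(x)=e^{-i\pi x}Q(e^{2\pi ix/n})$. Then $T=A_{n,Q}$ is nilpotent, and the eigenvalues of $2T_{\alpha}$ are
\[
(-1)^kf(k+\alpha/\pi),\qquad 0\le k<n.
\]
\end{Lemma}

\begin{proof}
Let $S=A_{n,z}$, so that $T=Q(S)$, and let $\omega=e^{2i\alpha}$. The Clark unitary $W=S+\omega S^{*(n-1)}$ of \cite{Cl} has the $n$th roots of $\omega$ as its eigenvalues. It satisfies $W^j=S^j+\omega S^{*(n-j)}$ for $0<j<n$. Therefore
\[
Q(W)=T+\omega T^*=2e^{i\alpha}T_\alpha .
\]
The eigenvalues of the left side are $Q(e^{2\pi i(k+\alpha/\pi)/n})=e^{i\alpha}(-1)^kf(k+\alpha/\pi)$.
\end{proof}

\section{Matrices with real spectrum}\label{se:real}

Equation \eqref{eq:kmoment} says that $\mu_T$ reproduces harmonic functions at the eigenvalues of $T$, up to a radial average. We first prove the corresponding inequality for logarithms.

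\begin{Lemma}\label{le:log}
For $T\in M_n$ and $\zeta\ne0$,
\[
\int\log\Big|1-\frac z\zeta\Big|\,d\mu_T(z)\ \ge\ \sum_j\int_0^1\log\Big|1-\frac{t\lambda_j(T)}\zeta\Big|\,\frac{1-t}{t}\,dt .
\]
\end{Lemma}

\begin{proof}
For $\zeta_\alpha\ne0$ let $g_\alpha(x)=\log|1-x/\zeta_\alpha|$. Its value at $x=\zeta_\alpha$ affects neither side of \eqref{eq:He}. The equality case of \eqref{eq:Jensen} gives
\[
\E\,g_\alpha(z_\alpha)=\E\log|(\zeta-z)_\alpha|-\E\log|\zeta_\alpha|=\log|1-z/\zeta|.
\]
For real $y$ we have $\int_0^1\big|\log|1-ty|\big|\,dt/t\le C\log^2(2+|y|)$. So \eqref{eq:He}, applied to $|g_\alpha|$, shows that
\[
\int|g_\alpha(z_\alpha)|\,d\mu_T\le Cn\log^2\big(2+\|T\|/|\zeta_\alpha|\big),
\]
which is integrable in $\alpha$. We may therefore average \eqref{eq:He} over $\alpha$ and use Fubini's theorem on both sides. The result is
\[
\int\log\Big|1-\frac z\zeta\Big|\,d\mu_T(z)=\int_0^1\Big(\E\log|\det2(\zeta-tT)_\alpha|-n\log|\zeta|\Big)\frac{1-t}{t}\,dt .
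\]
Now apply \eqref{eq:Jensen} with $S=\zeta-tT$.
\end{proof}

\begin{Proposition}\label{pr:sub}
Let $p>0$. Suppose that $U$ is subharmonic on $\C$, that $U(0)=0$, and that $U(tz)=t^pU(z)$ for $t>0$. Then
\[
p(p+1)\int U\,d\mu_T\ \ge\ \sum_jU(\lambda_j(T)),\qquad T\in M_n.
\]
\end{Proposition}

\begin{proof}
Let $D$ be an open disk centered at $0$ that contains the spectrum of $T$ and the closure of the support of $\mu_T$. Let $\rho$ be the Riesz measure of $U$. By homogeneity $\rho(\{|\zeta|<r\})=Cr^p$, so $\int_D|\zeta|^{-q}\,d\rho<\infty$ for $q=\frac12\min\{p,1\}$. The Riesz decomposition can thus be written
\[
U(z)=h(z)+\int_D\log|1-z/\zeta|\,d\rho(\zeta),\qquad z\in D,
\]
where $h$ is harmonic in $D$ and $h(0)=0$.

Expanding $h$ in a power series and using \eqref{eq:kmoment}, we get
\[
\int h\,d\mu_T=\sum_j\int_0^1h(t\lambda_j(T))\,\frac{1-t}t\,dt.
\]
Next, integrate the inequality of Lemma~\ref{le:log} against $\rho$ over $D$. Since $\log^+|1-z/\zeta|\le C|z/\zeta|^q$, the positive parts on both sides are integrable, and the order of integration may be changed. Adding the two results gives
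\[
\int U\,d\mu_T\ge\sum_j\int_0^1U(t\lambda_j(T))\,\frac{1-t}t\,dt=\frac1{p(p+1)}\sum_jU(\lambda_j(T)).\qedhere
\]
\end{proof}

We can now state the transference principle.

\begin{Theorem}\label{th:transfer}
Let $p>0$, let $\kappa$ be a finite signed measure on $[0,2\pi]$, and let $K\subset\C$ contain $0$. Suppose that
\[
\int\|F_\alpha\|_p^p\,d\kappa(\alpha)\ge0
\]
for every analytic polynomial $F$ with $F(0)\in K$. Then
\[
\int\|T_\alpha\|_p^p\,d\kappa(\alpha)\ge0
\]
for every square matrix $T$ whose spectrum lies in $K$.
\end{Theorem}

\begin{proof}
Let $V(z)=\int|z_\alpha|^p\,d\kappa(\alpha)$, and define $U$ as in Lemma~\ref{le:Poletsky}. Then $U\le V$, and $U$ is homogeneous of degree $p$. The hypothesis says that $U\ge0$ on $K$. In particular $U(0)=0$, so $U$ is subharmonic. By \eqref{eq:pmoment} and Proposition~\ref{pr:sub},
\[
\int\|T_\alpha\|_p^p\,d\kappa=p(p+1)\int V\,d\mu_T\ge p(p+1)\int U\,d\mu_T\ge\sum_jU(\lambda_j(T))\ge0.\qedhere
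\]
\end{proof}

\begin{Corollary}\label{co:GK}
If $1<p<\infty$ and $T\in M_n$ has real spectrum, then
\begin{align}
\|\Im T\|_p&\le\cot\Big(\frac\pi{2p^*}\Big)\|\Re T\|_p,\label{eq:GK}\\
\E\|T_\alpha\|_p^p&\le c_p\csc^p\Big(\frac\pi{2p^*}\Big)\|\Re T\|_p^p.\label{eq:EV}
\end{align}
\end{Corollary}

\begin{proof}
Since $\E\|F_\alpha\|_p^p=c_p\|F\|_p^p$, the first two inequalities of Lemma~\ref{le:scalar} have the form required in Theorem~\ref{th:transfer}, with $K=\R$.
\end{proof}

Both constants are sharp, already for nilpotent matrices, by Theorem~\ref{th:equiv} below.

\begin{Remark}
Homogeneity is essential. If $F(0)=0$ and $|\Re F|\le1$, subordination to the conformal map onto a strip gives $\|\Im F\|_1<\frac34$. Yet for
$T=\left(\begin{smallmatrix}0&2\\0&0\end{smallmatrix}\right)$,
both $\Re T$ and $\Im T$ have eigenvalues $\pm1$. So this bound fails for matrices, even with the normalized trace.
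\end{Remark}

\section{The case of Toeplitz matrices}\label{se:Toeplitz}

Let $1<p<\infty$, and let $PW^p$ be the space of entire functions of exponential type at most $\pi$ that lie in $L^p(\R)$. For $f\in PW^p$ put
\[
\sigma_f(\alpha):=\sum_{k\in\Z}|f(k+\alpha/\pi)|^p,\qquad\text{so that}\qquad\E\,\sigma_f(\alpha)=\int_\R|f|^p .
\]
The Plancherel--P\'olya theorem \cite{Le} states that $f\mapsto(f(k))_{k\in\Z}$ is an isomorphism of $PW^p$ onto $\ell^p(\Z)$. In particular, $\sigma_f(\alpha)\le C\int_\R|f|^p$ uniformly in $\alpha$.

\begin{Theorem}\label{th:equiv}
For $1<p<\infty$ and a finite signed measure $\kappa$ on $[0,2\pi]$, the following are equivalent.
\begin{enumerate}
\item $\int\|F_\alpha\|_p^p\,d\kappa\ge0$ for every analytic polynomial $F$ with $F(0)=0$.
\item $\int\|T_\alpha\|_p^p\,d\kappa\ge0$ for every nilpotent matrix $T$.
\item $\int\sigma_f(\alpha)\,d\kappa\ge0$ for every $f\in PW^p$.
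\end{enumerate}
\end{Theorem}

\begin{proof}
Theorem~\ref{th:transfer} with $K=\{0\}$ shows that (1) implies (2).

Assume (2). On $\R$ we have $c_p|f|^p=\frac1{2\pi}\int_0^{2\pi}|\Re(e^{i\tau}f)|^p\,d\tau$, so it is enough to prove (3) for $f$ real on $\R$. Since $p>1$, the finitely supported sequences with $\sum(-1)^ja_j=0$ are dense in $\ell^p$. We may therefore assume that
\[
f(x)=\sum_ja_j\frac{\sin\pi(x-j)}{\pi(x-j)}
\]
for a real sequence of this kind. For even $n$ define
\[
f_n(x)=\sum_ja_j\frac{\sin\pi(x-j)}{n\tan(\pi(x-j)/n)}=\frac1n\sum_ja_j\Big(\sum_{|m|<n/2}e^{2\pi im(x-j)/n}+\cos\pi(x-j)\Big).
\]
The cosine terms cancel, so the real $n$-periodic function $f_n$ has the form in Lemma~\ref{le:Clark}. That lemma and (2) give
\[
\int\sum_{-n/2<k\le n/2}|f_n(k+\alpha/\pi)|^p\,d\kappa(\alpha)\ge0.
\]
Now $f_n\to f$ pointwise. Also $|f_n(x)|\le C/(1+|x|)$ for $|x|\le n/2+2$ and all large $n$, with $C$ independent of $n$. Dominated convergence yields (3).

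Assume (3), and let $F$ be an analytic polynomial with $F(0)=0$. Fix a nonzero real Schwartz function $\phi$ with spectrum in $[-1,1]$. For large integers $m$, the function
\[
f(x)=\phi(x/m^2)\,\Re\big(e^{-i\pi x}F(e^{2\pi ix/m})\big),\qquad x\in\R,
\]
has spectrum in $[-\pi,\pi]$, so it belongs to $PW^p$. Splitting the sum $\sigma_f(\alpha)$ into residue classes modulo $m$ produces Riemann sums, and we find that
\[
m^{-2}\sigma_f(\alpha)\to\|F_\alpha\|_p^p\int_\R|\phi|^p
\]
uniformly in $\alpha$. This proves (1).
\end{proof}

\begin{Corollary}\label{co:RT}
For $1<p<\infty$ and $0<\beta<1$, the operator \eqref{eq:RT} has norm $\gamma_p(\pi\beta)$ on $\ell^p(\Z)$. In particular, $\|R_{1/2}\|=\cot(\pi/2p^*)$.
\end{Corollary}

\begin{proof}
If $f\in PW^p$ and $f(j)=(-1)^ja_j$, then $f(k+\beta)=(-1)^k(R_\beta a)_k$. So $\|R_\beta\|\le C$ is statement (3) for $\kappa=C^p\delta_0-\delta_{\pi\beta}$. Statement (1) for this measure is $\gamma_p(\pi\beta)\le C$.
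\end{proof}

\begin{Corollary}\label{co:PP}
For $1<p<\infty$ and $f\in PW^p$,
\[
c_p\sec^p\Big(\frac\pi{2p^*}\Big)\sum_{k\in\Z}|f(k)|^p\ \le\ \int_\R|f|^p\ \le\ c_p\csc^p\Big(\frac\pi{2p^*}\Big)\sum_{k\in\Z}|f(k)|^p,
\]
and both constants are sharp.
\end{Corollary}

\begin{proof}
Apply Theorem~\ref{th:equiv} to the last two inequalities of Lemma~\ref{le:scalar}.
\end{proof}

By \cite{Lu}, these are also the best constants, uniform in $n$, in the Marcinkiewicz--Zygmund inequalities for polynomials of degree less than $n$ sampled at the $n$th roots of unity.

\section{The triangular projection}\label{se:proj}

The triangular projection is a statement about two analytic objects, so a measure on the plane does not capture it directly. Our starting point is the identity
\begin{equation}\label{eq:start}
G(G+H^*)^*=GG^*+GH,
\end{equation}
in the spirit of the Cotlar-type identities used in \cite{GK,NR}. When $G$ and $H$ are lower triangular and $H$ has zero diagonal, the right side is a positive matrix plus a nilpotent one. We must show that such a sum cannot be small. The argument depends on whether $s=p/2$ is below or above $2$.

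\subsection{Exponents below two}
The next lemma is modeled on the function $\Re(gh)^{p/2}$ of Hollenbeck and Verbitsky \cite{HV}.

\begin{Lemma}\label{le:small}
Let $1<s<2$ and $\theta=\pi/2s$. If $P\in M_n$ is positive definite and $N\in M_n$ is nilpotent, then
\[
\tr\big(P^{s-2}(P+N)(P+N)^*\big)\ge\sin^2\theta\,\tr P^s .
\]
\end{Lemma}

\begin{proof}
For $\lambda,t>0$ put $w=\lambda e^{i\theta}\cos\theta$ and $\omega_t(\lambda)=|t+w|^{-2}$. Let $W_t=\omega_t(P)$. We apply the inequality $\tr M-n\ge\log\det M$ to
\[
M=W_t^{1/2}(t+N)(t+N)^*W_t^{1/2}.
\]
Since $\det(t+N)=t^n$ and $\tr N=0$, the result is
\begin{equation}\label{eq:AMGM}
\tr(W_tNN^*)+2\Re\tr\big((tW_t-t^{-1})N\big)+\tr\big(t^2W_t-1-\log(t^2W_t)\big)\ge0 .
\end{equation}
We integrate this against $t^{s-1}dt$ over $(0,\infty)$. Let $I_2$, $I_1$, $I_0$ be the corresponding integrals of the scalar functions
\[
\omega_t,\qquad t\omega_t-t^{-1},\qquad t^2\omega_t-1-\log(t^2\omega_t).
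\]
All three converge absolutely, because $1<s<2$.

To evaluate them we use
\[
\int_0^\infty\frac{t^{s-2}}{t+w}\,dt=Bw^{s-2},\qquad B=\frac\pi{\sin\pi(s-1)}>0,
\]
together with the identities
\[
t\omega_t=\frac1{\Im w}\Im\frac w{t+w},\qquad t^2\omega_t-1=-\frac1{\Im w}\Im\frac{w^2}{t+w}.
\]
As $s\theta=\pi/2$, they give
\[
I_2=B\,\frac{\Im w^{s-1}}{\Im w}=B|w|^{s-2}\cot\theta,\qquad I_1=-B\,\frac{\Im w^s}{\Im w}=-\frac{B|w|^{s-1}}{\sin\theta}.
\]
Moreover,
\[
|w|^2I_2+2(\Re w)I_1+I_0=2\Re\int_0^\infty\Big(\log\Big(1+\frac wt\Big)-\frac wt\Big)t^{s-1}dt=-\frac{2B}s\Re w^s=0.
\]
Here the integral is found by differentiating in $w$. It follows that $I_0=B|w|^s\cot\theta$.

Since $|w|=\lambda\cos\theta$, with $C=B\cos^{s-2}\theta\cot\theta>0$ we have
\[
I_2=C\lambda^{s-2},\qquad I_1=-C\lambda^{s-1},\qquad I_0=C\lambda^s\cos^2\theta .
\]
So \eqref{eq:AMGM} integrates to
\[
\tr(P^{s-2}NN^*)-2\Re\tr(P^{s-1}N)+\cos^2\theta\,\tr P^s\ge0.
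\]
Replacing $N$ by $-N$ gives the lemma.
\end{proof}

\subsection{Exponents at least two}
In this range we argue by duality from \eqref{eq:EV}. That requires a comparison between the singular values of a matrix and those of its rotated real parts.

\begin{Lemma}\label{le:rot}
If $0<r\le2$ and $T\in M_n$, then $c_r\|T\|_r^r\le\E\|T_\alpha\|_r^r$.
\end{Lemma}

\begin{proof}
For $r=2$ the two sides are equal, so let $r<2$. Fix $t>0$. The map $X\mapsto t+T^*X^{-1}T$ preserves the compact convex set $\{X: t\le X\le t+\|T\|^2/t\}$. By Brouwer's theorem it has a fixed point $X$. As in the usual construction of spectral factors, for $u=ie^{-i\alpha}$ we have
\[
(1-\bar uT^*X^{-1})\,X\,(1+uX^{-1}T)=t+uT-\bar uT^*=t+2iT_\alpha .
\]
Jensen's inequality, applied to the determinants of the first and third factors, gives
\begin{equation}\label{eq:factor}
\tfrac12\,\E\log\det(t^2+4T_\alpha^2)\ge\log\det X .
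\end{equation}

Let $x_1\ge\dots\ge x_n$ be the eigenvalues of $X$, and let $s_1\ge\dots\ge s_n$ be the singular values of $T$. Since $T^*X^{-1}T=X-t$, there is a unitary $W$ with $T=X^{1/2}W(X-t)^{1/2}$. Horn's inequality (see \cite{Bh}) yields
\[
\prod_{j\le k}s_j\le\prod_{j\le k}\sqrt{x_j(x_j-t)},\qquad1\le k\le n .
\]
The function
\[
g(y)=\tfrac12\,\E\log(t^2+4y^2\cos^2\alpha)=\log\frac{t+\sqrt{t^2+4y^2}}2
\]
is increasing and convex in $\log y$, and $g\big(\sqrt{x(x-t)}\big)=\log x$ for $x\ge t$. By weak majorization, $\sum_jg(s_j)\le\log\det X$. Combining this with \eqref{eq:factor}, we obtain
\[
\E\sum_j\log\Big(1+\frac{4s_j^2\cos^2\alpha}{t^2}\Big)\le\E\,\tr\log\Big(1+\frac{4T_\alpha^2}{t^2}\Big).
\]
Integrate against $t^{r-1}dt$. This finishes the proof, because $\int_0^\infty\log(1+y^2/t^2)\,t^{r-1}dt$ is a finite positive multiple of $|y|^r$.
\end{proof}

\begin{Lemma}\label{le:large}
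Let $2\le s<\infty$. If $R\in M_n$ is Hermitian and $N\in M_n$ is nilpotent, then
\[
\|R+N\|_s\ge\sin(\pi/2s)\,\|R\|_s .
\]
\end{Lemma}

\begin{proof}
Choose an orthonormal basis in which $N$ is strictly lower triangular, and let $r=s/(s-1)\in(1,2]$. Choose a Hermitian $Y$ with $\|Y\|_r=1$ and $\tr RY=\|R\|_s$. Let $T$ be the lower triangular matrix with real diagonal such that $\Re T=Y$. Then $T$ has real spectrum and $r^*=s$. So Lemma~\ref{le:rot} and \eqref{eq:EV} give $\|T\|_r\le\csc(\pi/2s)$. Since $\tr NT=0$,
\[
\|R\|_s=\Re\tr RT=\Re\tr\big((R+N)T\big)\le\csc(\pi/2s)\,\|R+N\|_s.\qedhere
\]
\end{proof}

\subsection{The norm of the projection}
Given an ordered orthogonal decomposition of $\C^n$, let $\mathcal TX$ be the block lower triangular part of $X$, including the diagonal blocks.

\begin{Theorem}\label{th:proj}
For $1<p<\infty$, every such decomposition, and every $X\in M_n$,
\[
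\|\mathcal TX\|_p\le\frac1{\sin(\pi/p)}\|X\|_p .
\]
No smaller constant works for all $n$, even for $1\times1$ blocks.
\end{Theorem}

\begin{proof}
The map $\mathcal T$ is an orthogonal projection on $S_2^n$. By duality we may assume that $p>2$. Put $G=\mathcal TX$, $H=(X-G)^*$ and $s=p/2$. Then $X=G+H^*$, and $N=GH$ is strictly block lower triangular, hence nilpotent.

If $p\ge4$, then \eqref{eq:start}, Lemma~\ref{le:large} and H\"older's inequality give
\[
\sin(\pi/p)\,\|G\|_p^2=\sin(\pi/2s)\,\|GG^*\|_s\le\|GX^*\|_s\le\|G\|_p\|X\|_p .
\]

If $2<p<4$, apply Lemma~\ref{le:small} with $P=GG^*+\epsilon$. By \eqref{eq:start} we have $P+N=GX^*+\epsilon$, so
\[
\sin(\pi/p)\,\|G\|_p^{p/2}\le\|P^{(s-2)/2}(GX^*+\epsilon)\|_2\le\|P^{(s-2)/2}GX^*\|_2+\sqrt n\,\epsilon^{s/2}.
\]
Since $s<2$, we have $G^*P^{s-2}G=(G^*G+\epsilon)^{s-2}G^*G\le(G^*G)^{s-1}$. Hence
\[
\|P^{(s-2)/2}GX^*\|_2^2\le\tr\big((G^*G)^{s-1}X^*X\big)\le\|G\|_p^{p-2}\|X\|_p^2 .
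\]
Letting $\epsilon\to0$ proves the inequality.

For sharpness, note that $\mathcal TA_{n,\psi}=A_{n,P_+\psi}$. By Lemma~\ref{le:Szego}, any admissible constant is at least the norm of $P_+$ on scalar $L^p$. That norm is at least $1/\sin(\pi/p)$ by a result of Gohberg and Krupnik (see \cite{HV}).
\end{proof}

\section{More general settings}\label{se:general}

We now return to the dual extremal problem \eqref{eq:dual}, with matrix symbols.

\begin{Theorem}\label{th:cb}
Let $1<p<\infty$ and $d\ge1$. On $L^p(\T;S_p^d)$, conjugation has norm $\cot(\pi/2p^*)$ and $P_+$ has norm $1/\sin(\pi/p)$. Consequently \eqref{eq:HV} holds for all $\psi\in L^p(\T;S_p^d)$, and its constant is sharp.
\end{Theorem}

\begin{proof}
The lower bounds come from scalar functions. For the upper bounds it suffices to consider a trigonometric polynomial $\psi$.

The estimate for $P_+$ follows from Theorem~\ref{th:proj} with $d\times d$ blocks, the identity $\mathcal TA_{n,\psi}=A_{n,P_+\psi}$, and Lemma~\ref{le:Szego}.

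For conjugation, replace $\psi$ by $\left(\begin{smallmatrix}0&\psi\\\psi^*&0\end{smallmatrix}\right)$, so that $\psi$ takes Hermitian values. Then $T=A_{n,\psi+i\widetilde\psi}$ is block triangular with Hermitian diagonal blocks, and therefore has real spectrum. Its real and imaginary parts are $A_{n,\psi}$ and $A_{n,\widetilde\psi}$. Apply \eqref{eq:GK} and Lemma~\ref{le:Szego}.

Finally, the isometry $\psi\mapsto\bar z\psi^*$ intertwines $P_+$ and $P_-$, so they have the same norm. Since $P_-(\psi-g)=P_-\psi$ for $g\in H^p$, we obtain \eqref{eq:HV} together with its sharpness.
\end{proof}

The conjecture of Gohberg and Krein was stated for Volterra operators, that is, compact operators on Hilbert space with spectrum $\{0\}$. It follows from the matrix case.

\begin{Theorem}\label{th:Volterra}
If $1<p<\infty$ and $T$ is a Volterra operator with $\Re T\in S_p$, then $\|\Im T\|_p\le\cot(\pi/2p^*)\|\Re T\|_p$. The constant is sharp.
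\end{Theorem}

\begin{proof}
Let $\epsilon>0$. By the triangular representation of Volterra operators \cite[Ch.~I]{GK}, there is a finite orthogonal decomposition in which $T$ is block triangular with diagonal blocks of norm less than $\epsilon$. Replace each diagonal block by its real part. This gives an operator $T'$ with $\Re T'=\Re T$ and $\|T-T'\|<\epsilon$.

Let $\Pi$ be a finite rank orthogonal projection that commutes with the decomposition. The compression $\Pi T'\Pi$ has real spectrum, so \eqref{eq:GK} gives
\[
\|\Pi(\Im T')\Pi\|_p\le\cot(\pi/2p^*)\|\Re T\|_p.
\]
Let $\Pi$ increase to the identity, then let $\epsilon\to0$, using the lower semicontinuity of the Schatten norm. Sharpness follows from Theorem~\ref{th:equiv} and Lemma~\ref{le:scalar}.
\end{proof}

Our method is limited to homogeneous inequalities and does not decide the endpoint problem.

\begin{Question}
What is the best weak-type $(1,1)$ constant in \eqref{eq:GK}? Is it the same as for scalar functions?
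\end{Question}

\begin{thebibliography}{99}

\bibitem{BK1} R.~Ba\~nuelos and M.~Kwa\'snicki, \emph{On the $\ell^p$-norm of the discrete Hilbert transform}, Duke Math. J. \textbf{168} (2019), 471--504.

\bibitem{BK2} R.~Ba\~nuelos and M.~Kwa\'snicki, \emph{The $\ell^p$ norm of the Riesz--Titchmarsh transform for even integer $p$}, J. London Math. Soc. \textbf{109} (2024).

\bibitem{Bh} R.~Bhatia, \emph{Matrix analysis}, Springer, 1997.

\bibitem{BS} S.~Bu and W.~Schachermayer, \emph{Approximation of Jensen measures by image measures under holomorphic functions and applications}, Trans. Amer. Math. Soc. \textbf{331} (1992), 585--608.

\bibitem{CGRT} I.~Chalendar, S.~R. Garcia, W.~T. Ross, and D.~Timotin, \emph{An extremal problem for characteristic functions}, arXiv:1307.2646.

\bibitem{Cl} D.~N. Clark, \emph{One dimensional perturbations of restricted shifts}, J. Analyse Math. \textbf{25} (1972), 169--191.

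\bibitem{Es} M.~Ess\'en, \emph{A superharmonic proof of the M. Riesz conjugate function theorem}, Ark. Mat. \textbf{22} (1984), 241--249.

\bibitem{Gam} T.~W. Gamelin, \emph{Uniform algebras and Jensen measures}, Cambridge University Press, 1978.

\bibitem{GK} I.~C. Gohberg and M.~G. Krein, \emph{Theory and applications of Volterra operators in Hilbert space}, Amer. Math. Soc., 1970.

\bibitem{He} O.~Hein\"avaara, \emph{Tracial joint spectral measures}, Invent. Math. \textbf{239} (2025); arXiv:2310.03227.

\bibitem{HKV} B.~Hollenbeck, N.~J. Kalton, and I.~E. Verbitsky, \emph{Best constants for some operators associated with the Fourier and Hilbert transforms}, Studia Math. \textbf{157} (2003), 237--278.

\bibitem{HV} B.~Hollenbeck and I.~E. Verbitsky, \emph{Best constants for the Riesz projection}, J. Funct. Anal. \textbf{175} (2000), 370--392.

\bibitem{La} E.~Laeng, \emph{Remarks on the Hilbert transform and on some families of multiplier operators related to it}, Collect. Math. \textbf{58} (2007), 25--44.

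\bibitem{Le} B.~Ya. Levin, \emph{Lectures on entire functions}, Amer. Math. Soc., 1996.

\bibitem{Lu} D.~S. Lubinsky, \emph{On sharp constants in Marcinkiewicz--Zygmund and Plancherel--Polya inequalities}, Proc. Amer. Math. Soc. \textbf{142} (2014), 3575--3584.

\bibitem{Ma} V.~I. Matsaev, \emph{Volterra operators obtained from self-adjoint operators by perturbation}, Dokl. Akad. Nauk SSSR \textbf{139} (1961), 810--813.

\bibitem{NR} S.~Neuwirth and \'E.~Ricard, \emph{Transfer of Fourier multipliers into Schur multipliers and sumsets in a discrete group}, Canad. J. Math. \textbf{63} (2011), 1161--1187.

\bibitem{Pi} S.~K. Pichorides, \emph{On the best values of the constants in the theorems of M. Riesz, Zygmund and Kolmogorov}, Studia Math. \textbf{44} (1972), 165--179.

\bibitem{Po} E.~A. Poletsky, \emph{Plurisubharmonic functions as solutions of variational problems}, Proc. Sympos. Pure Math. \textbf{52}, Part 1 (1991), 163--171.

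\bibitem{Ti} E.~C. Titchmarsh, \emph{Reciprocal formulae involving series and integrals}, Math. Z. \textbf{25} (1926), 321--347; correction, \textbf{26} (1927), 496.

\bibitem{Ve} I.~E. Verbitsky, \emph{Estimate of the norm of a function in a Hardy space in terms of the norms of its real and imaginary parts}, Amer. Math. Soc. Transl. (2) \textbf{124} (1984), 11--15.

\end{thebibliography}

\end{document}
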